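# Sharp Kakeya estimates over non-archimedean local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arsovski and Salvatore proved that Kakeya sets in $K^n$ have Hausdorff dimension $n$ for every non-archimedean local field $K$. We determine exactly which Hausdorff gauge measures are positive on all Kakeya sets. We also prove the Kakeya maximal inequality with the optimal power of the logarithm and an asymptotically optimal constant. On an affine chart of directions we compute the operator norm exactly. It follows that the least density of a Kakeya set in $(\mathbb F_q[t]/t^k)^n$ or $(\mathbb Z/p^k)^n$ has order $k^{-(n-1)}$. For $n\ge3$ the previous lower bound had order $k^{-n}$.

## 1. Introduction

Let $K$ be a non-archimedean local field of any characteristic, with ring of integers $O$, uniformizer $\pi$, residue field $\mathbb F_q$ and $|\pi|=1/q$. Fix $n\ge2$ and put
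$$R_k=O/\pi^kO,\qquad N=\frac{q^n-1}{q-1}.$$
Give $K^n$ the supremum norm and the Haar measure with $|O^n|=1$. We use two sets of directions, each with its normalized Haar measure:
$$S=\{v\in O^n:|v|=1\},\qquad A=\{1\}\times O^{n-1}.$$
A *segment* in direction $v$ is a set $b+Ov$. A *Kakeya set* is a compact set containing a segment in every direction $v\in S$. For $k\ge1$, the Kakeya maximal function $\mathcal M_kf(v)$ is the supremum over $b\in K^n$ of the average of $|f|$ on the tube $b+Ov+\pi^kO^n$.

For $\Omega\in\{S,A\}$, let $\rho_k(\Omega)$ be the least density of a subset of $R_k^n$ containing a line $b+R_kv$ for every $v\in\Omega$. We identify subsets of $R_k^n$ with unions of cosets of $\pi^kO^n$ in $O^n$.

### Previous results

Ellenberg, Oberlin and Tao [EOT] proposed these problems after Dvir's solution of the finite field Kakeya problem [Dv]. Kakeya sets can have measure zero [DH, F]. They have Hausdorff dimension $n$, by Arsovski [A] in characteristic zero and Salvatore [S] in positive characteristic. The best quantitative results that I know of are the following.

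* Over $\mathbb F_q((t))$, Salvatore [S] proved $\rho_k(S)\gtrsim_{n,q}k^{-n}$ and $\|\mathcal M_kf\|_n^n\lesssim_{n,q}k^{n+2}\|f\|_n^n$.
* Over $\mathbb Q_p$, Dhar [D1] proved $\rho_k(S)\ge(2(k+\lceil\log_pn\rceil))^{-n}$, and $\rho_k(S)\ge(k+1)^{-n}(1+n/p)^{-n}$ for $p>n$. His maximal inequality [D2] also loses the $n$-th power of a logarithm.
* For $p\ge3$ and $k=1+p+\dots+p^s$, Dhar [D1] constructed examples giving $\rho_k(S)\le(1-1/p)^{-n}k^{-(n-1)}$.
* For $n=2$, Caruso [Ca], refining [DH], proved $\rho_k(S)\ge(1+\frac{q-1}{q+1}k)^{-1}$.
* For $k=1$, Bukh and Chao [BC] proved $\rho_1(S)\ge(2-1/q)^{-(n-1)}$.

Thus the correct power of $k$ was undetermined for $n\ge3$.

### New results

A *gauge* is a nondecreasing function $h:[0,\infty)\to[0,\infty)$, positive on $(0,\infty)$, with $h(0+)=0$. Write $\mathcal H^h$ for its Hausdorff measure and put
$$\varphi(k)=\inf_{l\ge k}q^{ln}h(q^{-l}).$$
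If $h(r)/r^n$ is nonincreasing in $r$, this is simply $q^{kn}h(q^{-k})$. Consider the series
$$\sum_{k\ge1}\varphi(k)^{-1/(n-1)},\tag{1}$$
which is regarded as divergent if $\varphi$ vanishes.

**Theorem 1 (exact gauge criterion).**

(a) *Suppose that (1) converges. Let $E\subset K^n$, and suppose that for every $v$ in a subset of $S$ of positive outer measure there is $b_v$ such that $\{t\in O:b_v+tv\in E\}$ has positive outer measure. Then $\mathcal H^h(E)=\infty$.*

(b) *If (1) diverges, there is a Kakeya set $E\subset O^n$ with $\mathcal H^h(E)=0$.*

Part (a) applies to all the $c$-Kakeya sets of [S]. Taking $h(r)=r^s$ with $0<s<n$ recovers the main theorem of that paper. For gauges given near zero by
$$h(r)=r^n\Big(\log\frac1r\Big)^{n-1}\Big(\log\log\frac1r\Big)^{\gamma},$$
all Kakeya sets have positive measure if and only if $\gamma>n-1$.

Put
$$C_k=\frac{\big((q-1)k+q+1\big)^{n-1}}{N}.$$
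Since $N\ge q^{n-1}$, we have $C_k\le(k+1)^{n-1}$ for $k\ge1$.

**Theorem 2 (sharp maximal inequality).** *For every $k\ge1$,*
$$\|\mathcal M_k\|^n_{L^n(K^n)\to L^n(A)}=\big(1+(1-1/q)k\big)^{n-1},$$
*and*
$$\frac{\big((q-1)k+N^{1/(n-1)}\big)^{n-1}}{N}\le\|\mathcal M_k\|^n_{L^n(K^n)\to L^n(S)}\le C_k .$$

Here $q<N^{1/(n-1)}\le q+1$, so the last two bounds differ by a factor $1+O_n(1/(qk))$.

**Theorem 3 (smallest Kakeya sets).** *For every $k\ge1$,*
$$\frac1{C_k}\le\rho_k(S)\le\frac{2^{n-1}}{C_k},\qquad \rho_k(A)\ge\big(1+(1-1/q)k\big)^{-(n-1)}.$$
*The last inequality is an equality when $k=q+q^2+\dots+q^s$. Moreover,*
$$\liminf_{k\to\infty}k^{n-1}\rho_k(S)=\frac{q^n-1}{(q-1)^n}.$$

These lower bounds contain those of Caruso and of Bukh and Chao as special cases. I do not determine whether the lower limit is a limit.

**Corollary 4.** *Let $\tau(M)$ be the number of divisors of $M$. For $f:(\mathbb Z/M)^n\to[0,\infty)$ put $f^*(v)=\max_b\sum_{t\in\mathbb Z/M}f(b+tv)$. Averaging over the vectors $v$ that are nonzero modulo every prime dividing $M$, we have*
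$$\mathbb E_v\,f^*(v)^n\le\tau(M)^{n-1}\sum_xf(x)^n.$$
*In particular, Kakeya sets in $(\mathbb Z/M)^n$ have at least $M^n/\tau(M)^{n-1}$ points.*

The corresponding set bounds in [D1, D2] lose at least $\tau(M)^n$. In Section 5 we show that the gauge criterion also holds for Kakeya sets in $\mathbb R^2$, which answers a question left open by Keich [K].

### Method

We embed $R_k$ in the torsion of a formal group and reduce an auxiliary polynomial modulo the maximal ideal. This idea is Arsovski's [A], and its Lubin–Tate form is Salvatore's [S]. We use multiplicities as in [DKSS, D1], and an averaging argument as in [DD, D2].

There are two new steps. First, we interpolate only in the $n-1$ variables transverse to a direction. This forces the lowest homogeneous part of the reduced polynomial to vanish to high order at the rational points of projective space, and it saves a factor of $k$. A related saving for $k=1$ occurs in [BC]. Second, we test the polynomial on all formal arcs that agree with a given line modulo $X^{q^k}$. The multiplicities can then tend to infinity without any loss, which gives exact constants.

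## 2. The maximal inequality

Fix $k\ge1$ and put $Q=q^k$. For $f:R_k^n\to[0,\infty)$ write
$$f^*(v)=\max_{b\in R_k^n}\sum_{s\in R_k}f(b+sv).$$
We treat the two sets of directions together, with the following notation.

| $\Omega$ | $\Xi$ | $\nu=\#\Xi$ | $d_0$ | $\mathcal G$ |
|---|---|---|---|---|
| $S$ | $\mathbb P^{n-1}(\mathbb F_q)$ | $N$ | $q+1$ | $GL_n(O)$ |
| $A$ | $\{\xi\in\mathbb P^{n-1}(\mathbb F_q):\xi_1\ne0\}$ | $q^{n-1}$ | $q$ | matrices in $GL_n(O)$ with first row $(1,0,\dots,0)$ |

Let $\mu$ be the probability measure on $\Omega$. The compact group $\mathcal G$ acts transitively on $\Omega$ and preserves $\mu$. Put $B=(q-1)k+d_0$. Our main task is to prove
$$\int_\Omega f^*(v)^n\,d\mu(v)\le\frac{B^{n-1}}{\nu}\sum_{x\in R_k^n}f(x)^n.\tag{2}$$

### 2.1. Formal arcs

Let $L$ be the completion of an algebraic closure of $K$, with valuation ring $O_L$, maximal ideal $\mathfrak m_L$ and residue field $\kappa$. The field $\kappa$ is infinite.

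We use the following standard facts from Lubin–Tate theory [LT]. There are a commutative formal group law $F\in O[[X,Y]]$ and endomorphisms $[a](X)=aX+\cdots\in O[[X]]$ of $F$, for $a\in O$, such that
$$[a+b]=F([a],[b]),\quad[ab]=[a]\circ[b],\quad[1]=X,\quad[\pi]=\pi X+X^q.$$
The roots of the polynomial $[\pi^k]$ lie in $\mathfrak m_L$. Under these operations they form an $O$-module isomorphic to $R_k$.

Fix an isomorphism $\iota$ from $R_k$ onto this module. We apply $\iota$, $F$ and $[\,\cdot\,]$ coordinatewise to vectors.

Let $e_a\in\kappa[[X]]$ be the reduction of $[a]$, and let $\operatorname{ord}$ denote order of vanishing at $X=0$. Then $e_{\pi^j}=X^{q^j}$, and
$$\operatorname{ord}(e_a-e_b)=q^j\quad\text{if }|a-b|=q^{-j}.\tag{3}$$
Indeed, $F(X,Y)-X$ is $Y$ times a unit, so $e_a-e_b$ is $e_{a-b}$ times a unit. Also $e_{u\pi^j}=e_u(X^{q^j})$ has order $q^j$ when $u\in O^\times$.

For $v\in S$, put $e_v=(e_{v_1},\dots,e_{v_n})$ and
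$$\operatorname{Arc}(v)=e_v+X^Q\kappa[[X]]^n.$$
These arcs have zero constant term. For $g$ in $\mathcal R=\kappa[[z_1,\dots,z_n]]$ define
$$w_v(g)=\min_{a\in\operatorname{Arc}(v)}\operatorname{ord}g(a(X)).$$
For integers $T\ge0$ let
$$I_T=\{g\in\mathcal R:w_v(g)\ge T\text{ for all }v\in\Omega\},\qquad D(T)=\dim_\kappa\mathcal R/I_T.$$
The ideal $I_T$ contains $(z_1,\dots,z_n)^T$, so $D(T)$ is finite.

In the next two lemmas, fix $m:R_k^n\to\mathbb Z_{\ge0}$ and put
$$\mathfrak a=\{g\in\mathcal R:w_v(g)\ge m^*(v)\text{ for all }v\in\Omega\}.$$

**Lemma 5.** $\displaystyle\dim_\kappa\mathcal R/\mathfrak a\le\sum_x\binom{m(x)+n-1}{n}.$

*Proof.* The ideal $\mathfrak a$ contains a power of $(z_1,\dots,z_n)$, so $\mathcal R/\mathfrak a$ has a finite basis of monomials. Suppose the inequality fails. By counting linear conditions, some nonzero $L$-linear combination $G$ of these monomials vanishes to order at least $m(x)$ at $\iota(x)$ for every $x$. Divide $G$ by a coefficient of largest absolute value. Then $G\in O_L[z]$, and its reduction $g$ is a nonzero combination of the basis monomials. Hence $g\notin\mathfrak a$.

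Take $v\in\Omega$ and $a=e_v+X^Qu\in\operatorname{Arc}(v)$. Lift $u$ to $\tilde u\in O_L[[X]]^n$, choose $b$ attaining $m^*(v)$, and set
$$\Gamma(X)=F\big(\iota(b),[v](X)\big)+[\pi^k](X)\,\tilde u(X)\in O_L[[X]]^n.$$
Then $\Gamma$ reduces to $a$, and $\Gamma(\iota(s))=\iota(b+sv)$ for all $s\in R_k$.

For $\lambda\in\mathfrak m_L$, evaluation at $\lambda$ maps $O_L[[X]]$ onto $O_L$ with kernel $(X-\lambda)$. Thus the elements $X-\iota(s)$ are pairwise non-associate primes, and $X-\iota(s)$ divides every coordinate of $\Gamma-\iota(b+sv)$. Expanding $G$ at $\iota(b+sv)$ shows that $(X-\iota(s))^{m(b+sv)}$ divides $G\circ\Gamma$. Consequently
$$\prod_{s\in R_k}(X-\iota(s))^{m(b+sv)}\quad\text{divides}\quad G\circ\Gamma\quad\text{in }O_L[[X]].$$
Reducing modulo $\mathfrak m_L$ gives $\operatorname{ord}g(a)\ge m^*(v)$. Therefore $g\in\mathfrak a$, a contradiction. ∎

**Lemma 6.** $\displaystyle\dim_\kappa\mathcal R/\mathfrak a\ge\int_\Omega D(m^*(v))\,d\mu(v).$

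*Proof.* For $\gamma\in\mathcal G$, let $\Phi_\gamma\in\mathcal R^n$ have as its $i$-th coordinate the sum of $e_{\gamma_{i1}}(z_1),\dots,e_{\gamma_{in}}(z_n)$ under the reduced group law. Then
$$\Phi_1=\mathrm{id},\qquad\Phi_\gamma\circ\Phi_{\gamma'}=\Phi_{\gamma\gamma'},\qquad\Phi_\gamma(e_v)=e_{\gamma v}.$$
So $\Phi_\gamma$ maps $\operatorname{Arc}(v)$ into $\operatorname{Arc}(\gamma v)$, and $g\mapsto g\circ\Phi_\gamma$ is a linear bijection of each $I_j$.

Fix $j\ge0$, and put $n_j=\dim I_j/I_{j+1}$ and $\Omega_j=\{v\in\Omega:m^*(v)>j\}$. For an arc $a$, let $\ell_a(g)$ be the coefficient of $X^j$ in $g(a)$. As $a$ ranges over $\bigcup_{v\in\Omega}\operatorname{Arc}(v)$, the common kernel of these functionals on $I_j$ is $I_{j+1}$. We can therefore choose $v_i\in\Omega$ and $a_i\in\operatorname{Arc}(v_i)$, for $1\le i\le n_j$, such that the $\ell_{a_i}$ are linearly independent on $I_j$.

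Since $\ell_{\Phi_\gamma(a)}(g)=\ell_a(g\circ\Phi_\gamma)$, the functionals $\ell_{\Phi_\gamma(a_i)}$ are independent on $I_j$ for every $\gamma$. For Haar-random $\gamma$, each $\gamma v_i$ has law $\mu$. Hence for some $\gamma$ at least $n_j\mu(\Omega_j)$ indices satisfy $\gamma v_i\in\Omega_j$. The corresponding functionals vanish on $I_{j+1}+\mathfrak a$, so
$$\dim\frac{I_j+\mathfrak a}{I_{j+1}+\mathfrak a}\ge n_j\,\mu(\Omega_j).$$
Sum over $j$, using $I_0=\mathcal R$ and $D(T)=\sum_{j<T}n_j$. ∎

### 2.2. A lower bound for $D(T)$

Multi-indices $\alpha$ below lie in $\mathbb Z_{\ge0}^{n-1}$, and $|\alpha|$ is the sum of their entries. The next lemma refines the interpolation argument behind the discrete valuation Schwartz–Zippel lemma of [A, S].

**Lemma 7.** *Let $g=g_d+g_{d+1}+\cdots\in I_T$, where $g_i$ is homogeneous of degree $i$ and $d<T$. Then $g_d$ vanishes to order at least $\frac{T-d}{(q-1)k}$ at every point of $\Xi$.*

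*Proof.* Terms of degree at least $T$ lie in $I_T$, so we may assume that $g$ is a polynomial. After permuting coordinates if $\Omega=S$, we may write the given point as $\xi=(1,\xi_2,\dots,\xi_n)$. Set
$$H(y_2,\dots,y_n)=X^{-d}g\big(X,X(\xi_2+y_2),\dots,X(\xi_n+y_n)\big)\in\kappa[X][y].$$
Modulo $X$ this is $g_d(1,\xi_2+y_2,\dots,\xi_n+y_n)$. We must show that the coefficient of $y^\alpha$ in $H$ is divisible by $X$ whenever $(q-1)k|\alpha|<T-d$.

*Interpolation nodes.* Label a set of representatives of $O/\pi O$ by $0,\dots,q-1$. For an integer $j\ge0$, form $a_j\in O$ by keeping the lowest $k-1$ base-$q$ digits of $j$, replacing each by its representative, and replacing $q$ by $\pi$. Choose distinct $u_0,u_1,\ldots\in\kappa$ and lifts $\tilde\xi_i\in O$ of $\xi_i$. Define
$$y_{i,j}=X^{-1}\big(e_{\tilde\xi_i+\pi a_j}(X)+u_jX^Q\big)-\xi_i\in X\kappa[[X]].$$
For all $j_2,\dots,j_n$, the tuple $(X,X(\xi_2+y_{2,j_2}),\dots,X(\xi_n+y_{n,j_n}))$ lies in $\operatorname{Arc}(v)$ for some $v\in A\subset\Omega$. Hence
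$$\operatorname{ord}H(y_{2,j_2},\dots,y_{n,j_n})\ge T-d.\tag{4}$$

Let $j\ne l$, and let $q^c$ be the largest power of $q$ dividing $j-l$. If $c\le k-2$, then (3) gives $\operatorname{ord}(y_{i,j}-y_{i,l})=q^{c+1}-1$. Otherwise $a_j=a_l$ and this order is $q^k-1$. In both cases
$$\operatorname{ord}(y_{i,j}-y_{i,l})=(q-1)\sum_{s=0}^{k-1}q^s\,\mathbf 1_{\{q^s\mid j-l\}}.$$
For $0\le j\le r$, at most $r/q^s$ integers $l\in[0,r]\setminus\{j\}$ are congruent to $j$ modulo $q^s$. Therefore
$$\operatorname{ord}\prod_{0\le l\le r,\ l\ne j}(y_{i,j}-y_{i,l})\le(q-1)kr.\tag{5}$$

*Divided differences.* Consider
$$\Delta=\sum_{j_2=0}^{\alpha_2}\cdots\sum_{j_n=0}^{\alpha_n}\frac{H(y_{2,j_2},\dots,y_{n,j_n})}{\prod_{i=2}^n\prod_{0\le l\le\alpha_i,\ l\ne j_i}(y_{i,j_i}-y_{i,l})}.$$
By (4) and (5), $\operatorname{ord}\Delta\ge T-d-(q-1)k|\alpha|>0$.

The divided difference of $y^c$ at $r+1$ distinct nodes is zero for $c<r$. For $c\ge r$ it is the complete homogeneous symmetric polynomial of degree $c-r$ in the nodes. All our nodes are divisible by $X$. Thus $\Delta$ is congruent modulo $X$ to the coefficient of $y^\alpha$ in $H$, which proves the lemma. ∎

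**Lemma 8.** *Let $r\ge0$ and $d\ge\nu-1+d_0r$. The Taylor coefficients of order at most $r$ at the points of $\Xi$ are linearly independent functionals on the forms of degree $d$ over $\kappa$.*

*Proof.* For $\xi\in\Xi$, choose an index $c$ with $\xi_c\ne0$, taking $c=1$ if $\Omega=A$. Normalize $\xi_c=1$. We take Taylor coefficients at $\xi$ in the chart $z_c=1$, with coordinates $y_i=z_i-\xi_i$. For $i\ne c$ put
$$W_i=z_c^qz_i-z_cz_i^q\quad(\Omega=S),\qquad W_i=z_1^{q-1}z_i-z_i^q\quad(\Omega=A).$$
These forms have degree $d_0$, vanish on $\Xi$, and equal $y_i-y_i^q$ in our chart.

Let $P_\xi$ be a product of $\nu-1$ linear forms that vanishes on $\Xi\setminus\{\xi\}$ but not at $\xi$. For $|\alpha|\le r$ consider the degree $d$ form
$$z_c^{\,d-(\nu-1)-d_0|\alpha|}\,P_\xi\prod_{i\ne c}W_i^{\alpha_i}.$$
Its lowest-order part at $\xi$ is a nonzero multiple of $y^\alpha$. At every other point of $\Xi$ it vanishes to order greater than $|\alpha|$. If the pairs $(\xi,\alpha)$ are ordered by $|\alpha|$, the matrix of Taylor coefficients of these forms is triangular with nonzero diagonal. ∎

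**Lemma 9.** $\displaystyle D(T)\ge\frac{\nu\,(T-\nu)_+^n}{n!\,B^{n-1}}.$

*Proof.* Let $V_d$ be the space of degree $d$ parts of elements of $I_T\cap(z_1,\dots,z_n)^d$. Filtering by degree gives $D(T)=\sum_{d<T}\operatorname{codim}V_d$, where the codimension is taken among forms of degree $d$. By Lemmas 7 and 8,
$$\operatorname{codim}V_d\ge\nu\cdot\#\big\{\alpha:\ \nu-1+d_0|\alpha|\le d<T-(q-1)k|\alpha|\big\}.$$
Sum over $d$ and compare with an integral:
$$D(T)\ge\nu\sum_\alpha\big(T-\nu-B|\alpha|\big)_+\ge\nu\int_{[0,\infty)^{n-1}}\Big(T-\nu-B\sum_iy_i\Big)_+dy=\frac{\nu(T-\nu)_+^n}{n!\,B^{n-1}}.\qquad∎$$

### 2.3. Proofs of Theorem 2 and Corollary 4

*Upper bounds.* Apply Lemmas 5, 6 and 9 to $m=\lceil\lambda f\rceil$, where $\lambda>0$. Since $m^*\ge\lambda f^*$,
$$\frac{\nu}{n!\,B^{n-1}}\int_\Omega(\lambda f^*-\nu)_+^n\,d\mu\le\sum_x\binom{\lceil\lambda f(x)\rceil+n-1}{n}.$$
Divide by $\lambda^n$ and let $\lambda\to\infty$. This proves (2).

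Now let $f\in L^n(O^n)$, and let $f_k:R_k^n\to[0,\infty)$ record the averages of $|f|$ on cosets of $\pi^kO^n$. Then $\mathcal M_kf=q^{-k}f_k^*$, and $q^{-kn}\sum f_k^n\le\|f\|_n^n$ by Jensen's inequality. So (2) gives
$$\int_\Omega(\mathcal M_kf)^n\,d\mu\le\frac{B^{n-1}}\nu\|f\|_n^n.$$
Every tube lies in a single coset of $O^n$. Summing over these cosets extends the inequality to $L^n(K^n)$. The constant $B^{n-1}/\nu$ equals $C_k$ for $\Omega=S$, and $(1+(1-1/q)k)^{n-1}$ for $\Omega=A$.

*Lower bounds.* For $0\le j<k$ put
$$U_j=\{tv:|t|=q^{-j},\ v\in\Omega\},\qquad p_j=(q-1)q^{-j-1}.$$
Then $|U_j|=(q-1)\nu q^{-(j+1)n}$. Also put $U_k=\pi^kO^n$ and $p_k=q^{-k}$. The sets $U_0,\dots,U_k$ are disjoint unions of cosets of $\pi^kO^n$. For each $v\in\Omega$, the set $U_j$ occupies a proportion $p_j$ of the tube $Ov+\pi^kO^n$. Let
$$f=\sum_{j=0}^k\big(p_j/|U_j|\big)^{1/(n-1)}\mathbf 1_{U_j}.$$
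Both $\|f\|_n^n$ and the average of $f$ on each such tube equal
$$Z=\sum_{j=0}^k\big(p_j^n/|U_j|\big)^{1/(n-1)}=1+(q-1)k\,\nu^{-1/(n-1)}.$$
Hence $\|\mathcal M_k\|^n\ge Z^{n-1}$. Substituting $\nu=q^{n-1}$ and $\nu=N$ completes the proof of Theorem 2. ∎

*Proof of Corollary 4.* For $M=p^k$, use (2) with $K=\mathbb Q_p$ and $C_k\le(k+1)^{n-1}$. Suppose that $M=M_1M_2$ with coprime factors. By the Chinese remainder theorem, directions are pairs of directions and lines are products of lines. Put $g_{v_2}(x_1)=f(x_1,\cdot)^*(v_2)$. Then $f^*(v_1,v_2)\le g_{v_2}^*(v_1)$. By induction on the number of prime factors,
$$\mathbb E_{v_1,v_2}f^*(v_1,v_2)^n\le\tau(M_1)^{n-1}\sum_{x_1}\mathbb E_{v_2}g_{v_2}(x_1)^n\le\tau(M)^{n-1}\sum_xf(x)^n.$$
For the indicator of a Kakeya set, $f^*\equiv M$. ∎

## 3. Small Kakeya sets

Fix a set of representatives of $O/\pi O$, and use them as digits to write each $u\in O$ as $\sum_{j\ge0}u_j\pi^j$. For a sequence $c=(c_j)_{j\ge0}$ in $O$, define
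$$\psi_t(u)=\sum_{j\ge0}(t-c_j)u_j\pi^j,\qquad E(c)=\big\{(t,\psi_t(u^{(2)}),\dots,\psi_t(u^{(n)})):t,u^{(2)},\dots,u^{(n)}\in O\big\}.$$
The set $E(c)$ is compact. Since $\psi_t(u)=tu+\psi_0(u)$, it contains a segment in every direction of $A$.

Digit constructions of this kind appear in [K] over $\mathbb R$ and in [D1] over $\mathbb Z/p^k$. The following version of Dhar's construction allows balls of different sizes, which is needed for Theorem 1.

Say that a ball $J\subset O$ of radius $q^{-s}$ is *caught at $\beta$* if
$$|t-c_{\beta+i}|\le q^{-(s-i)}\qquad(t\in J,\ 0\le i<s).$$

**Lemma 10.** *If $J$ is caught at $\beta$, then $E(c)\cap(J\times O^{n-1})$ is covered by at most $q^{\beta n}$ balls of radius $q^{-\beta-s}$. Their total measure is at most $q^{-sn}$.*

*Proof.* For $t\in J$, every term of $\psi_t(u)$ with $j\ge\beta$ is divisible by $\pi^{\beta+s}$. A point of the set is therefore determined modulo $\pi^{\beta+s}$ by $t\bmod\pi^{\beta+s}$ and the first $\beta$ digits of each $u^{(i)}$. Each of these $n$ data has $q^\beta$ possible values. ∎

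**Lemma 11.** *Let $\beta_0\ge0$ and $1\le s_1\le\dots\le s_M$ be integers with $\sum_mq^{-s_m}=1$. There are a partition of $O$ into balls $J_m$ of radius $q^{-s_m}$ and a finite block $c_{\beta_0},\dots,c_{\beta_0+\ell-1}$ with the following property. Whatever the other terms of $c$ are, each $J_m$ is caught at some $\beta_m$ satisfying*
$$\beta_0\le\beta_m\le\beta_0+2m,\qquad\beta_m+s_m\le\beta_0+\ell.$$
*If all $s_m$ equal $s$, one can take $\ell=q+\dots+q^s$.*

*Proof.* Divide $[0,1)$ into consecutive intervals of lengths $q^{-s_m}$. They are $q$-adic intervals, because their lengths are nonincreasing. Matching digit strings turns them into a partition of $O$ into balls $J_1,\dots,J_M$ in lexicographic order.

The balls in $O$ containing some $J_m$ form a tree with root $O$ and leaves $J_m$. Every internal vertex has $q$ children. List the vertices in post-order: first list the subtrees of the children, in lexicographic order, and then the vertex itself. Number the list from $\beta_0$ to $\beta_0+\ell$, so that the root comes last. For $\beta_0\le j<\beta_0+\ell$, let $c_j$ be any point of the ball in position $j$.

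Let $\beta_m$ be the position of $J_m$. Its $i$-th ancestor has position at least $\beta_m+i$, and every ball listed between $J_m$ and that ancestor is contained in the ancestor. Thus, for $i<s_m$, the point $c_{\beta_m+i}$ lies in the ball of radius $q^{-(s_m-i)}$ containing $J_m$. So $J_m$ is caught at $\beta_m$. Taking $i=s_m$ gives $\beta_m+s_m\le\beta_0+\ell$.

The vertices preceding $J_m$ form a forest with $m-1$ leaves, in which each internal vertex has $q\ge2$ children. There are at most $2(m-1)$ of them. The last assertion follows by counting the non-root vertices. ∎

### Proof of Theorem 3

The lower bounds follow by applying Theorem 2 to indicator functions.

*Equality on the affine chart.* Let $k=q+\dots+q^s$. Apply Lemma 11 with $\beta_0=0$, $M=q^s$ and all $s_m=s$. By Lemma 10, $E(c)$ is covered by balls of radius at least $q^{-k}$ and total measure at most $q^{-s(n-1)}$. Since $q^s=1+(1-1/q)k$, the lower bound for $\rho_k(A)$ is attained.

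*Passing to all directions.* With the convention $\rho_0(A)=1$, we have
$$\rho_k(S)\le Nq^{1-n}\rho_{k-1}(A).\tag{6}$$
To see this, apply $\operatorname{diag}(1,\pi,\dots,\pi)$ to a set attaining $\rho_{k-1}(A)$. The image is a union of cosets of $\pi^kO^n$ of measure $q^{1-n}\rho_{k-1}(A)$. It contains a segment in every direction that reduces to $[1:0:\dots:0]$. A union of $N$ images of this set under $GL_n(O)$ contains a segment in every direction.

For $k=1+q+\dots+q^s$, inequality (6) gives
$$\rho_k(S)\le Nq^{-(s+1)(n-1)}=\frac{N}{((q-1)k+1)^{n-1}}.$$
Together with $\rho_k(S)\ge1/C_k$, this gives the stated lower limit.

*An upper bound for every $k$.* We use independent copies of Caruso's planar random construction [Ca]. Attach an independent uniform digit $\omega(u_0,\dots,u_j)$ to every nonempty finite digit string, and set
$$\chi(u)=\sum_{j\ge0}\omega(u_0,\dots,u_j)\pi^j.$$
Fix $t,x\in O$. The condition $tu+\chi(u)\equiv x\pmod{\pi^j}$ depends only on the first $j$ digits of $u$. If a string satisfies it, each of its $q$ extensions satisfies the next congruence with probability $1/q$, independently of the others. The strings satisfying the condition thus form a Galton–Watson tree. The probability $\theta_j$ that it reaches level $j$ satisfies
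$$\theta_0=1,\qquad\theta_{j+1}=1-(1-\theta_j/q)^q.$$
Write $1-\theta_j/q=\exp(-2y)$ with $y>0$. Since $\tanh(qy)\le q\tanh y$,
$$\frac1{\theta_{j+1}}-\frac1{\theta_j}=\frac{1+\coth(qy)}2-\frac{1+\coth y}{2q}\ge\frac{q-1}{2q}.$$

Take independent copies $\chi_2,\dots,\chi_n$ of $\chi$. The set of all points
$$\big(t,\ tu^{(2)}+\chi_2(u^{(2)}),\ \dots,\ tu^{(n)}+\chi_n(u^{(n)})\big)$$
contains a segment in every direction of $A$. Its image in $R_j^n$ has expected density $\theta_j^{n-1}$. Hence
$$\rho_j(A)\le\Big(1+\frac{(q-1)j}{2q}\Big)^{1-n}.$$
Substituting $j=k-1$ into (6) gives $\rho_k(S)\le2^{n-1}/C_k$. ∎

## 4. Proof of the gauge criterion

If $\varphi(k)=0$ for some $k$, then $\liminf_lq^{ln}h(q^{-l})=0$. In that case $\mathcal H^h(O^n)=0$ and we are done. So assume that $\varphi>0$, and put
$$a(k)=\varphi(k)^{-1/(n-1)}.$$
This sequence is nonincreasing.

### 4.1. The convergent case

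We use the standard passage from maximal estimates to coverings (compare [K]), with Hölder's inequality in place of pigeonholing.

By countable subadditivity, there is $\varepsilon>0$ such that the directions $v$ for which $\{t\in O:b_v+tv\in E\}$ has outer measure at least $\varepsilon$ form a set of outer measure at least $\varepsilon$.

It suffices to consider covers by balls. Indeed, a bounded set of positive diameter lies in a ball of the same diameter, and countably many points can be covered at arbitrarily small cost.

Cover $E$ by balls of radii $q^{-k_j}$, with all $k_j\ge2^{i_0}$. For $i\ge i_0$, let $U_i$ be the union of the balls with $2^i\le k_j<2^{i+1}$, and let $H_i$ be the sum of $h(q^{-k_j})$ over those balls. We may assume that $\sum_iH_i<\infty$. By the definition of $\varphi$,
$$|U_i|\le H_i/\varphi(2^i)=H_i\,a(2^i)^{n-1}.$$

The set $U_i$ is a union of cosets of $\pi^{2^{i+1}}O^n$. Hence $\mathcal M_{2^{i+1}}\mathbf 1_{U_i}(v)$ is at least the measure of $\{t\in O:b_v+tv\in U_i\}$. It follows that $\sum_i\mathcal M_{2^{i+1}}\mathbf 1_{U_i}\ge\varepsilon$ on a subset of $S$ of measure at least $\varepsilon$. By Minkowski's inequality, Theorem 2 and Hölder's inequality,
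$$\varepsilon^{1+1/n}\le\sum_{i\ge i_0}\big(2^{i+2}a(2^i)\big)^{\frac{n-1}n}H_i^{\frac1n}\le\Big(\sum_{i\ge i_0}2^{i+2}a(2^i)\Big)^{\frac{n-1}n}\Big(\sum_iH_i\Big)^{\frac1n}.$$
By Cauchy condensation, the first factor on the right tends to zero as $i_0\to\infty$. Thus the cost $\sum_iH_i$ tends to infinity, uniformly over the covers. This proves Theorem 1(a). ∎

### 4.2. The divergent case

**Lemma 12.** *Let $a(k)>0$ be nonincreasing, with $\sum_ka(k)=\infty$. For every $\eta>0$ and every integer $\beta_0\ge0$ there are integers $1\le s_1\le\dots\le s_M$ such that*
$$\sum_{m=1}^Mq^{-s_m}=1,\qquad q^{-s_m}\le\eta\,a(\beta_0+2m+s_m).$$

*Proof.* For each $m\ge1$, let $s_m$ be the least $s\ge1$ with $q^{-s}\le\eta\,a(\beta_0+2m+s)$. Such an $s$ exists, since otherwise $\sum a(k)$ would converge. The sequence $s_m$ is nondecreasing because $a$ is nonincreasing.

We claim that $\sum_mq^{-s_m}=\infty$. Suppose not. Then $s_m\ge3$ for all large $m$. Put $k_m=\beta_0+2m+s_m$. Each integer $k\in[k_m,k_{m+1})$ has the form $\beta_0+2(m+1)+s$ with $s_m-2\le s<s_{m+1}$. For large $m$, minimality of $s_{m+1}$ gives $a(k)<q^{-s}/\eta$. Therefore
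$$\sum_{k_m\le k<k_{m+1}}a(k)\le\frac{2q^2}{\eta}\,q^{-s_m}.$$
Summing over $m$ contradicts the divergence of $\sum a(k)$. This proves the claim.

The partial sum $\sum_{l<m}q^{-s_l}$ is an integer multiple of $q^{-s_m}$. So the partial sums cannot jump over $1$, and one of them equals $1$. ∎

We now build $c$ in consecutive blocks. At stage $r=1,2,\dots$, let $\beta_0$ be the first unused index. Apply Lemma 12 with $\eta=1/r$, and append the block given by Lemma 11. In this process $\beta_0\to\infty$.

Consider stage $r$. By Lemma 10, the part of $E(c)$ over $J_m$ is covered by balls of radius $q^{-\beta_m-s_m}$ and total measure at most $q^{-s_mn}$. By the definition of $\varphi$, any ball of radius $q^{-k}$ can be partitioned into balls of total $h$-cost at most $2q^{-kn}\varphi(k)$. Hence $E(c)$ has a cover by balls of radius at most $q^{-\beta_0}$ whose cost is at most
$$2\sum_mq^{-s_mn}\varphi(\beta_m+s_m)\le2\sum_mq^{-s_m}\left(\frac{q^{-s_m}}{a(\beta_0+2m+s_m)}\right)^{n-1}\le2\eta^{n-1}.\tag{7}$$
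Letting $r\to\infty$ gives $\mathcal H^h(E(c))=0$.

Every $v\in S$ is a unit multiple of a vector with some coordinate equal to $1$. So a union of $n$ coordinate permutations of $E(c)$ is a Kakeya set. This proves Theorem 1(b). ∎

## 5. The Euclidean plane

Keich [K] placed the critical gauge for Kakeya sets in $\mathbb R^2$ between $r^2\log\frac1r$ and $r^2\log\frac1r(\log\log\frac1r)^{2+\varepsilon}$. He left open whether such a set can have measure zero for the gauge $r^2\log\frac1r$; see [CYZ]. The argument of Section 4 shows that it can.

**Theorem 13.** *Let $h$ be a gauge and put $\varphi(k)=\inf_{l\ge k}4^lh(2^{-l})$. If $\sum1/\varphi(k)<\infty$, then every subset of $\mathbb R^2$ containing a unit segment in every direction has infinite $\mathcal H^h$-measure. Otherwise some compact set with this property has $\mathcal H^h$-measure zero.*

*Proof.* Up to absolute constant factors, $\mathcal H^h$ can be computed with axis-parallel squares of side $2^{-k}$, each at cost $h(2^{-k})$. As before, we may assume $\varphi>0$. Put $a=1/\varphi$.

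Suppose that the series converges. Córdoba's theorem [Co] (see also [W]) states that the Kakeya maximal operator for $1\times\delta$ rectangles has norm $O(\sqrt{\log(1/\delta)})$ from $L^2(\mathbb R^2)$ to $L^2(S^1)$, for $\delta\le1/2$. Define $U_i$ and $H_i$ as in Section 4.1, using squares, and let $U_i'$ be the union of the tripled squares. Then $|U_i'|\le9H_i\,a(2^i)$, and $U_i'$ contains the $\delta_i$-neighbourhood of $U_i$, where $\delta_i=2^{-2^{i+1}}$. In any direction, the maximal function of $\mathbf 1_{U_i'}$ at scale $\delta_i$ is therefore at least the length of the intersection of $U_i$ with any unit segment in that direction. The calculation of Section 4.1 now applies with $n=2$, up to an absolute constant.

Suppose that the series diverges. For a sequence $c_j\in[0,1]$, let
$$E=\Big\{\Big(t,\sum_{j\ge1}(t-c_j)u_j2^{-j}\Big):t\in[0,1],\ u_j\in\{0,1\}\Big\}.$$
This set is compact and contains a unit segment of every slope in $[0,1]$.

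We again choose $c$ in blocks. At stage $r$, let $\beta_0\ge1$ be the first unused index, and apply Lemma 12 with $q=2$ and $\eta=1/r$. Divide $[0,1]$ into consecutive intervals $J_1,\dots,J_M$ of lengths $2^{-s_m}$. Append their left endpoints to $c$, followed by $s_M$ terms equal to $1$.

Put $\beta_m=\beta_0+m-1$. Since the lengths are nonincreasing,
$$|t-c_{\beta_m+i}|\le(i+1)2^{-s_m}\qquad(t\in J_m,\ 0\le i<s_m).$$
Using $|t-c_j|\le1$ for the later terms, we obtain
$$\sum_{j\ge\beta_m}|t-c_j|\,2^{-j}\le6\cdot2^{-\beta_m-s_m}\qquad(t\in J_m).$$
Over $J_m$, the set $E$ thus lies within this vertical distance of at most $2^{\beta_m}$ lines with slopes in $[0,1]$. It is covered there by $O(4^{\beta_m})$ squares of side $2^{-\beta_m-s_m}$. As in (7), subdividing these squares gives a cover of $E$ of cost $O(1/r)$. Hence $\mathcal H^h(E)=0$. The union of four images of $E$ under symmetries of the square contains a unit segment in every direction. ∎
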